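\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\mean}{mean}

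\title{Unique ergodicity for $\omega$-categorical structures\\ without algebraicity or imaginaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study invariant measures on minimal flows of automorphism groups. Angel, Kechris, and Lyons asked whether an amenable Polish group with metrizable universal minimal flow must be uniquely ergodic, and whether the invariant measure must then be carried by the comeager orbit. The broadest positive result, due to Jahel and Tsankov, applies to transitive $\omega$-categorical structures with no algebraicity and weak elimination of imaginaries. It treats only one flow, the space of linear orders.

We answer both questions affirmatively for the automorphism groups of all $\omega$-categorical structures with no algebraicity and weak elimination of imaginaries. We also determine the measure: it is uniform on the expansions of every finite substructure. As a consequence, for these groups, when the universal minimal flow is metrizable, amenability is equivalent to a counting condition.

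Our main technical contribution is a selection theorem. Given an invariant random cost on tuples, it finds an outcome in which the worst costs of the different types add up to no more than their expected costs, up to an arbitrarily small error. The proof uses Ramsey's theorem to turn a weak blow-up of the structure into a strong one. It then fixes the hidden randomness of the resulting contractible array one layer at a time.
\end{abstract}

\section{Introduction}
\subsection{The unique ergodicity problem}
In this paper, we show that for a large class of automorphism groups, a minimal flow cannot carry two different invariant probability measures. We first recall the relevant notions.

\begin{definition}[Unique ergodicity]
A \emph{flow} of a Polish group $G$ is a continuous action of $G$ on a nonempty compact Hausdorff space. It is \emph{minimal} if every orbit is dense. The \emph{universal minimal flow} is the minimal flow that maps onto all the others. The group $G$ is \emph{amenable} if every flow has an invariant probability measure, and \emph{extremely amenable} if every flow has a fixed point. It is \emph{uniquely ergodic} if every minimal flow has exactly one invariant probability measure.
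\end{definition}

It suffices to check amenability and unique ergodicity on the universal minimal flow~\cite{AKL}. Glasner and Weiss~\cite{GW} proved that the infinite symmetric group is uniquely ergodic. Angel, Kechris, and Lyons~\cite{AKL} proved the same for the automorphism groups of the random graph, of generic hypergraphs, and of several other structures. They raised two questions about an amenable Polish group $G$ with metrizable universal minimal flow.
\begin{itemize}
\item \textbf{Unique Ergodicity.} Is $G$ uniquely ergodic?
\item \textbf{Generic Point.} If so, is the invariant measure carried by the comeager orbit?
\end{itemize}
The first question has a positive answer for the homogeneous directed graphs~\cite{PS,Jahel}, and positive answers are preserved by group extensions~\cite{JZ}. The second has a negative answer for vector spaces over finite fields~\cite{Z14}. The broadest result on the first question concerns the following class.

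\begin{definition}[Plain structure]
Let $M$ be a countably infinite structure and $G=\Aut(M)$. Write $G_A$ for the pointwise stabilizer of $A\subseteq M$. We call $M$ \emph{plain} if the following hold.
\begin{itemize}
\item $M$ is \emph{$\omega$-categorical}: $G$ has finitely many orbits on $M^k$ for every $k$.
\item $M$ has \emph{no algebraicity}: for finite $A$, all orbits of $G_A$ on $M\setminus A$ are infinite.
\item $M$ has \emph{weak elimination of imaginaries}: every open subgroup of $G$ contains some $G_A$, with $A$ finite, as a subgroup of finite index.
\end{itemize}
\end{definition}

Examples include $(\Q,<)$, the random graph, the generic $K_n$-free graphs, generic hypergraphs, and the generic partial order. Jahel and Tsankov~\cite{JT} proved that if $M$ is plain and transitive, then the flow of linear orders on $M$ either has a fixed point or has a unique invariant measure. This settles the first question when the universal minimal flow consists of linear orders on $M$. It leaves open the case in which that flow carries further relations, which may have any arity and may satisfy nontrivial constraints.

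\subsection{Overview of our results and framework}\label{sec:results}
We settle both questions for all plain structures. Throughout the paper, $M$ is plain, $G=\Aut(M)$, and the universal minimal flow $X$ of $G$ is metrizable. All tuples are finite and have distinct entries.

The flow $X$ has the following description~\cite{Z16,MNT,NVT}. There is a closed extremely amenable subgroup $H\le G$ with finitely many orbits on each $M^k$. We call an $H$-orbit of tuples a \emph{type}. For a tuple $a$, let $\cT(a)$ be the set of types contained in $Ga$, and let $t(a)=|\cT(a)|$. These types correspond to the expansions of $a$, and $t(a)$ is its Ramsey degree. The group $G$ acts on $\prod_a\cT(a)$ by $(gx)(a)=x(g^{-1}a)$. Then $X$ is the orbit closure of the point $x_0$ given by $x_0(a)=Ha$, and $Gx_0$ is the comeager orbit.

\begin{theorem}\label{thm:main}
If $G$ is amenable, then $G$ is uniquely ergodic. The invariant measure $\mu$ on $X$ satisfies $\mu(Gx_0)=1$ and
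\[
\mu\{x: x(a)=T\}=\frac{1}{t(a)}\qquad\text{for every tuple $a$ and every $T\in\cT(a)$.}
\]
\end{theorem}

The main ingredient is the following result, which does not assume amenability.

\begin{theorem}[Selection theorem]\label{thm:selection-intro}
Let $G$ act ergodically on a standard probability space. Let $a$ be a $k$-tuple, and let $(f_v)_{v\in Ga}$ be bounded random variables with $gf_v=f_{gv}$ for all $g\in G$. Let $B_1,\dots,B_k\subseteq M$ be disjoint finite sets, and let $\cT$ be the set of types in $\cT(a)$ that meet $B_1\times\dots\times B_k$. Then for every $\varepsilon>0$, with positive probability,
\[
\sum_{\tau\in\cT}\ \max_{v\in\tau\cap(B_1\times\dots\times B_k)} f_v\ \le\ |\cT|\cdot\E f_a+\varepsilon .
\]
\end{theorem}

We deduce Theorem~\ref{thm:main} in three steps.
\begin{enumerate}
\item Every $x\in X$ defines a linear order on $M$. By~\cite{JT}, under any ergodic invariant measure, the order pattern of $a$ is uniformly distributed on a set of $m$ patterns.
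\item A partite construction shows that exactly $s=t(a)/m$ types have each pattern. It also shows that for suitable $B_1,\dots,B_k$, every $x\in X$ takes at least $s$ values on $Ga\cap(B_1\times\dots\times B_k)$.
\item If some type had conditional probability below $1/s$ given its pattern, the selection theorem would produce an $x$ that takes only $s-1$ values there.
\end{enumerate}

\begin{example}
Let $M$ be the generic two-graph: the vertices of the random graph, together with the triples that span an odd number of edges. A point of $X$ consists of a linear order and a graph with the prescribed odd triples (see~\cite{EHKN}). A pair has four types, so $m=s=2$. Suppose that under some invariant measure an increasing pair were an edge with probability less than $1/2$. Step~3 would then give, for any disjoint $B_1$ and $B_2$, a point of $X$ with no edges between them. This is impossible, because the two-graph determines the parity of the number of edges on a $4$-cycle, and this parity can be odd. In general we have no such explicit obstruction, and Step~2 takes its place.
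\end{example}

\paragraph{From weak to strong objects}
Our starting point is Makarychev's analysis of randomized reorderings for ordering CSPs~\cite{Mak}. There, Ramsey's theorem and compactness replace an arbitrary (\emph{weak}) random permutation by a \emph{strong} one, whose pattern probabilities do not depend on the location of the pattern. Strong permutations are then studied as contractible arrays. We apply the same two moves to blow-ups of $M$, and we repeat the Ramsey step each time we fix a layer of randomness. The strong transformations of~\cite{Mak} are exactly the $\Aut(\Q,<)$-invariant random orders of $\Q$. There are continuum many of them (see also~\cite{GO}), which shows that minimality cannot be dropped.

\paragraph{Scope}
We do not settle the Unique Ergodicity question for all Polish groups, or for all $\omega$-categorical structures. Vector spaces and the semigeneric directed graph, for instance, are not plain. Some restriction is necessary for the conclusion $\mu(Gx_0)=1$, by~\cite{Z14}.

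\paragraph{Related work}
The closest work is~\cite{JT}, and we use its two main theorems as black boxes. Crane and Towsner~\cite{CT} and Braunfeld, Jahel, and Marimon~\cite{BJM} describe invariant random expansions under additional amalgamation hypotheses. We need no such hypotheses and no restriction on arity.

Several of our tools are standard. Conditioning on reference points and the contraction argument in Section~\ref{sec:blowups} come from the theory of exchangeable arrays~\cite{Kallenberg,Austin}. The iterated Cauchy--Schwarz inequality is the one behind Gowers's box norms~\cite{Gowers}. Our use of Hilbert--Schmidt operators resembles the proof that graphons have compact automorphism groups~\cite{LS}. The partite construction is due to Ne\v{s}et\v{r}il and R\"odl~\cite{NR}.

\section{Technical overview of the selection theorem}
Suppose first that $f_v$ is a function of independent variables $\xi_S$, one for each subtuple $S$ of $v$, and that the function depends only on the type of $v$. We could then pick one good value for each set of coordinates and use it everywhere. We are not given such a representation, so we work with $\sigma$-algebras instead.

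We replace each point of $M$ by a sequence of indiscernible copies and set aside some of the copies as \emph{reference points}. To a set $S$ of the remaining points we attach the information $\cH_S$ carried by $S$ together with the reference points. These $\sigma$-algebras play the role of the variables $\xi_S$.

We then use the method of conditional expectations. For each $I\subseteq[k]$, in order of size, we fix the information attached to the subtuples with coordinate set $I$. The difficulty is that one subtuple $S$ lies in many tuples $v$, and a single outcome on $\cH_S$ must serve all of them.

We show that the functions $f_v$ with $v\supseteq S$ are close to the image of a ball under one Hilbert--Schmidt operator, which depends only on $S$ and the type of $v$. So they fall into a bounded number of small clusters. By the Ramsey property, we may assume that there is one cluster per type, and then one outcome does serve all $v$.

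The approximation error is small on average, but we need it to be small for every $v$. We therefore add to the cost a penalty for large errors and let the earlier steps avoid it. This requires the penalty to be again a function of the same kind as $f$, which is the purpose of Lemma~\ref{lem:local}.

\section{Applying the framework to amenability and to sparse random relations}
Theorem~\ref{thm:main} reduces amenability to counting. The ``if'' direction below is elementary (compare~\cite{PS}), and the ``only if'' direction is the new one.

\begin{corollary}
The group $G$ is amenable if and only if, for every tuple $b$ and every subtuple $a$ of $b$, each type in $\cT(a)$ is the restriction of exactly $t(b)/t(a)$ types in $\cT(b)$.
\end{corollary}
\begin{proof}
If $G$ is amenable, compute $\mu\{x(a)=T\}$ by summing over the extensions of $T$, and apply Theorem~\ref{thm:main} to $a$ and $b$. Conversely, the condition says that the uniform distributions on the sets $\cT(a)$ are consistent under restriction. They define an invariant measure on $X$.
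\end{proof}

Theorem~\ref{thm:selection-intro} gives a density statement whose threshold does not depend on the sizes of the sets $B_i$.

\begin{corollary}
Let $Z$ be an ergodic invariant random subset of $Ga$ with $\Pr(a\in Z)<1/t(a)$. For all disjoint finite sets $B_1,\dots,B_k$, with positive probability $Z$ is disjoint from $B_1\times\dots\times B_k$.
\end{corollary}
\begin{proof}
Take $f_v=\one[v\in Z]$, and choose $\varepsilon$ so that $t(a)\,\E f_a+\varepsilon<1$.
\end{proof}

\section{Preliminaries}
\subsection{The universal minimal flow}
We use three standard properties of $X$ and $H$~\cite{KPT,NVT}. They follow from the definition of $X$, the minimality of $X$, and the extreme amenability of $H$, respectively.
\begin{itemize}
\item[(L)] For every $x\in X$ and finite $B\subseteq M$, there is $g\in G$ with $x(v)=Hgv$ for all tuples $v$ from $B$.
\item[(E)] For every tuple $a$, there is a finite $B$ such that, for every $g\in G$, the set $gB$ contains tuples of all $t(a)$ types in $\cT(a)$.
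\item[(R)] For every finite $B$ and all $k,r$, there is a finite $C$ with the following property. For every $r$-coloring of the $k$-tuples from $C$, there is $h\in H$ such that $hB\subseteq C$ and $k$-tuples from $hB$ of the same type have the same color.
\end{itemize}
We call such a set $C$ a \emph{Ramsey witness} for $B$ and $r$ colors. We also use that $\Aut(\Q,<)$ is extremely amenable, which is a form of Ramsey's theorem~\cite{Pestov}.

\subsection{The theorems of Jahel and Tsankov}
Let $G$ act on a standard probability space, preserving the measure. As usual, the action on the measure algebra is assumed to be continuous. For finite $A\subseteq M$, let $\cF_A$ be the $\sigma$-algebra of events fixed by $G_A$ up to null sets. For infinite $A$, let $\cF_A$ be generated by the $\cF_{A'}$ with $A'\subseteq A$ finite. The action is \emph{ergodic} if $\cF_\varnothing$ is trivial.

\begin{theorem}[{\cite[Section 3]{JT}}]\label{thm:JT}
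For all $A,B\subseteq M$, the $\sigma$-algebras $\cF_A$ and $\cF_B$ are conditionally independent given $\cF_{A\cap B}$.
\end{theorem}

In particular, a random variable that is measurable with respect to both $\cF_A$ and $\cF_B$ is $\cF_{A\cap B}$-measurable. For an ergodic action, the $\sigma$-algebras of disjoint sets are independent.

\begin{theorem}[{\cite[Theorem 1.2]{JT}}]\label{thm:JT-orders}
If a plain structure is transitive, then either its automorphism group preserves a linear order, or the uniformly random order is its only invariant random linear order.
\end{theorem}

\subsection{Notation}
Let $[k]=\{1,\dots,k\}$. For a $k$-tuple $v$ and $I\subseteq[k]$, let $v_I$ be the subtuple with coordinates in $I$. For a type $\tau$, the set $\tau_I=\{v_I:v\in\tau\}$ is again a type. We identify a tuple with the set of its entries when convenient. Identities between random variables hold almost surely.

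\section{From weak to strong blow-ups}\label{sec:blowups}
In this section and the next, we fix an ergodic action of $G$ on a standard probability space.

\subsection{Existence of a strong blow-up}
Let $\Lambda$ be the ordered set formed by three copies $\Lambda_-<\Lambda_0<\Lambda_+$ of $\Q$. It is isomorphic to $\Q$. We identify $\Lambda_0$ with $\Q$, so that it contains the positive integers. The \emph{fiber} of $u\in M$ is $\{u\}\times\Lambda$. Let $W$ be the group of all maps $(u,q)\mapsto(hu,\phi_u(q))$, where $h\in H$ and each $\phi_u$ is an order automorphism of $\Lambda$. For $h\in H$, let $\hat h\in W$ be the map $(u,q)\mapsto(hu,q)$.

\begin{definition}
An injection $j:M\times\Lambda\to M$ is a \emph{weak blow-up} if
\begin{itemize}
\item[(B1)] $(j(v_1,q_1),\dots,j(v_n,q_n))\in Gv$ for every tuple $v$ and all $q_1,\dots,q_n\in\Lambda$.
\end{itemize}
It is a \emph{strong blow-up} if in addition
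\begin{itemize}
\item[(B2)] $j(wp)\in G\,j(p)$ for every tuple $p$ from $M\times\Lambda$ and every $w\in W$.
\end{itemize}
\end{definition}

\begin{lemma}
A strong blow-up exists.
\end{lemma}
\begin{proof}
An injection $j$ defines a function $\theta_j:p\mapsto G\,j(p)$ on tuples from $M\times\Lambda$. These functions lie in a product of finite sets, and they form a closed subset of it. Indeed, suppose that $\theta$ agrees with some $\theta_j$ on each finite set. We can then realize $\theta$ one point at a time, since two realizations on the same finite set differ by an element of $G$.

Condition (B1) can be met on any finite set $B\times\Lambda'$. Start with $B$, and process its points in turn. Replace the current point $b$ with $|\Lambda'|$ distinct points from its orbit under the pointwise stabilizer of all other current points. This orbit is infinite because $M$ has no algebraicity. Each step preserves the property that any choice of one point for each element of $B$ gives a $G$-translate of $B$.

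By compactness, the functions $\theta_j$ of weak blow-ups form a nonempty compact set, and $W$ acts on it. The copies of $\Aut(\Lambda)$, one for each fiber, commute and act continuously. Each is extremely amenable, so finitely many of them have a common fixed point. By compactness, so do all of them. The group $H$ acts continuously on the set of their common fixed points, and so it fixes one. This point satisfies (B2).
\end{proof}

We fix a strong blow-up and identify $M\times\Lambda$ with its image in $M$. By (B2), each $w\in W$ agrees on a finite set $U\subseteq M\times\Lambda$ with some $g\in G$. The action of $g$ on $\cF_U$ does not depend on the choice of $g$. Hence $W$ acts on the measure algebra of $\cF_{M\times\Lambda}$, with $w\cF_U=\cF_{wU}$ for every $U\subseteq M\times\Lambda$. If $w$ fixes $U$ pointwise, then it fixes every $\cF_U$-measurable random variable.

\subsection{Conditional independence}
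\begin{definition}
The points of $M\times\Lambda_0$ are \emph{base points}, and the points of $R=M\times(\Lambda_-\cup\Lambda_+)$ are \emph{reference points}. A finite set of base points is \emph{simple} if it has at most one point in each fiber. A \emph{complex} is a finite nonempty family of simple sets that is closed under taking subsets. For a simple set $S$ and a complex $\cJ$, let
\[
\cH_S=\cF_{S\cup R},\qquad \cH(\cJ)=\bigvee_{S\in\cJ}\cH_S .
\]
For nonempty $S$, let $\partial S$ be the complex of proper subsets of $S$.
\end{definition}

\begin{lemma}\label{lem:indep}
For any complexes $\cJ$ and $\cJ'$, the $\sigma$-algebras $\cH(\cJ)$ and $\cH(\cJ')$ are conditionally independent given $\cH(\cJ\cap\cJ')$.
\end{lemma}
\begin{proof}
Let $S$ be a simple set, and let $\cK$ be a complex with $\partial S\subseteq\cK$ and $S\notin\cK$. We first show that
\begin{equation}\label{eq:one-set}
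\E[Y\mid\cH(\cK)]=\E[Y\mid\cH(\partial S)]\qquad\text{for all }Y\in L^2(\cH_S).
\end{equation}
We may assume that $Y$ is $\cF_{S\cup R_0}$-measurable for a finite $R_0\subseteq R$. Let $V$ be the union of $S$ and all members of $\cK$. For finite $R_1$ with $R_0\subseteq R_1\subseteq R$, let
\[
\cD(R_1)=\bigvee_{p\in S}\cF_{R_1\cup(V\setminus\{p\})}.
\]
Some $w\in W$ fixes $S\cup R_1$ pointwise and maps $V\setminus S$ into $R$. To see this, consider one fiber. Move the points of $V$ above the point of $S$ into $\Lambda_+$, and the other points of $V\setminus S$ into $\Lambda_-$. We can do so without passing any point of $R_1$.

Then $wY=Y$ and $w\cD(R_1)\subseteq\cH(\partial S)$. Therefore $\|\E[Y\mid\cD(R_1)]\|_2\le\|\E[Y\mid\cH(\partial S)]\|_2$. Every member of $\cK$ misses a point of $S$, so as $R_1$ grows, $\cD(R_1)$ increases to a $\sigma$-algebra containing $\cH(\cK)$. Thus the left side of~\eqref{eq:one-set} has norm at most that of the right side. Since $\cH(\partial S)\subseteq\cH(\cK)$, the two sides are equal.

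Now list the sets $S_1,S_2,\dots$ of $\cJ\setminus\cJ'$ in order of size. Apply~\eqref{eq:one-set} to $S_i$ and $\cK=\cJ'\cup\{S_1,\dots,S_{i-1}\}$. The complex $(\cJ\cap\cJ')\cup\{S_1,\dots,S_{i-1}\}$ lies between $\partial S_i$ and $\cK$. Hence, given its $\sigma$-algebra, $\cH_{S_i}$ is conditionally independent of $\cH(\cJ')$. The chain rule for conditional independence completes the proof.
\end{proof}

The next lemma shows that conditioning on $\cH(\cJ)$ introduces no dependence on the reference points.

\begin{lemma}\label{lem:local}
Let $V$ be a finite set of base points, and let $\cJ$ be a complex of subsets of $V$. If $Y\in L^2(\cF_V)$, then $\E[Y\mid\cH(\cJ)]$ is $\cF_V$-measurable.
\end{lemma}
\begin{proof}
Let $R'\subseteq R$ contain infinitely many points of $\{u\}\times\Lambda_-$ and of $\{u\}\times\Lambda_+$ for every $u$. Put $\cD=\bigvee_{S\in\cJ}\cF_{S\cup R'}$. Every finite subset of $R$ can be moved into $R'$ by an element of $W$ that fixes $V$ pointwise. As in the previous proof, this gives $\|\E[Y\mid\cH(\cJ)]\|_2\le\|\E[Y\mid\cD]\|_2$. Since $\cD\subseteq\cH(\cJ)$, the two conditional expectations coincide. So $\E[Y\mid\cH(\cJ)]$ is $\cF_{V\cup R'}$-measurable. Apply this to two disjoint choices of $R'$ and use Theorem~\ref{thm:JT}.
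\end{proof}

\section{The selection theorem}
\subsection{Cost families}
Fix $k\geq 1$ and a set $\cT$ of $n\ge1$ types of $k$-tuples. In this section, $v$ ranges over the tuples whose type is in $\cT$. Define
\[
e(v)=((v_1,1),\dots,(v_k,k)),\qquad e_I(v)=\{(v_i,i):i\in I\}\quad\text{for }I\subseteq[k].
\]
A finite set $B\subseteq M$ is \emph{large} if every $\tau\in\cT$ meets $B^k$.

\begin{definition}
A \emph{family} is a collection $f=(f_v)$ of bounded random variables such that $f_v$ is $\cF_{e(v)}$-measurable and $\hat hf_v=f_{hv}$ for all $h\in H$. For large $B$, let
\[
\cost_B(f)=\sum_{\tau\in\cT}\ \max_{v\in\tau\cap B^k}f_v .
\]
Let $\mean(f)$ be the sum over $\tau\in\cT$ of the common value of $\E f_v$ for $v\in\tau$.
\end{definition}

\begin{theorem}\label{thm:selection}
For every family $f$, large $B$, and $\varepsilon>0$, we have $\Pr(\cost_B(f)\le\mean(f)+\varepsilon)>0$.
\end{theorem}

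This implies Theorem~\ref{thm:selection-intro}. There, the variables $f_{e(v)}$ form a family by (B1) and (B2). Let $B=\bigcup_iB_i$. By (B1), some $g\in G$ maps each $b\in B_i$ to $(b,i)$. So $(f_v)$ and $(f_{e(v)})$ have the same joint law on $B_1\times\dots\times B_k$.

List the subsets of $[k]$ in order of size as $I_0=\varnothing,I_1,I_2,\dots$. Let
\[
\cJ_l(v)=\{e_{I_0}(v),\dots,e_{I_l}(v)\},\qquad \cG_l(v)=\cH(\cJ_l(v)).
\]
A family has \emph{level} $l$ if each $f_v$ is $\cG_l(v)$-measurable. Every family has level $2^k-1$. By Lemma~\ref{lem:local}, if $f$ is a family, then the variables $\E[f_v\mid\cG_l(v)]$ form a family of level $l$. We prove Theorem~\ref{thm:selection} by induction on the level.

\subsection{Approximation by a common kernel}
Fix $l\ge1$ and let $I=I_l$. Consider $u=v_I$, and write $S=S_u=e_I(v)$. For $i\in I$, let $w_i\in W$ add $k$ to the second coordinate of each base point in the fiber of $v_i$ and fix all other points. For $\gamma\in\{0,1\}^I$, let $w_\gamma=\prod_iw_i^{\gamma_i}$. Let $\cC_u$ be the complex of all subsets of the sets $w_\gamma S$, and let
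\[
\cO_u=\cH(\cC_u\setminus\{S\}).
\]
All these objects depend only on $u$. Note that $\cH(\cC_u)=\cH_S\vee\cO_u$ and $\cH(\partial S)\subseteq\cO_u$.

\begin{lemma}\label{lem:kernel}
Let $f$ be a family of level $l$ with $|f_v|\le1$. There are $\cH(\cC_u)$-measurable variables $K_{\tau,u}$ with $|K_{\tau,u}|\le1$, and families $r^1,r^2,\dots$ of level $l$, with the following properties. For every $v\in\tau$ with $v_I=u$, we have $\|r^d_v\|_2\to0$ as $d\to\infty$, and
\[
f_v=r^d_v+\E[K_{\tau,u}\,z^d_v\mid\cG_l(v)]
\]
for some $(\cG_{l-1}(v)\vee\cO_u)$-measurable $z^d_v$ with $|z^d_v|\le2^d$.
\end{lemma}
\begin{proof}
\emph{Step 1: the kernel.} Let $V=\bigcup_\gamma w_\gamma S$, and define
\[
\Phi_v=\prod_\gamma w_\gamma f_v,\qquad K=\E[\Phi_v\mid\cH(\cC_u)].
\]
The variable $\Phi_v$ is $\cF_{e(v)\cup V}$-measurable, and $\cH(\cC_u)\subseteq\cF_{V\cup R}$. By Theorem~\ref{thm:JT},
\[
K=\E\big[\,\E[\Phi_v\mid\cF_V]\bigm|\cH(\cC_u)\big].
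\]
By Lemma~\ref{lem:local}, $K$ is $\cF_V$-measurable. Suppose that $v'\in\tau$ also has $v'_I=u$. Then $v'=hv$ for some $h\in H$ fixing $u$. The map $\hat h$ fixes $V$ pointwise and sends $\Phi_v$ to $\Phi_{v'}$. Hence $\E[\Phi_{v'}\mid\cF_V]=\E[\Phi_v\mid\cF_V]$. Thus $K=K_{\tau,u}$ depends only on $\tau$ and $u$.

\emph{Step 2: Cauchy--Schwarz.} Let $\cN=\{y\in L^2(\cH_S):\E[Ky\mid\cO_u]=0\}$. Call $\varphi$ a \emph{product} if $\varphi=\prod_{S'\in\cJ_{l-1}(v)}\varphi_{S'}$, where $\varphi_{S'}$ is $\cH_{S'}$-measurable and $|\varphi_{S'}|\le1$. We claim that
\begin{equation}\label{eq:orth}
\E[f_v\,y\,\varphi]=0\qquad\text{for every $y\in\cN$ and every product $\varphi$.}
\end{equation}
Put $p_i=(v_i,i)$. No member of $\cJ_{l-1}(v)$ contains $S$. So we can write $\varphi=\prod_{i\in I}\psi_i$, where $|\psi_i|\le1$ and $\psi_i$ is $\cH_{e(v)\setminus\{p_i\}}$-measurable.

Let $U$ consist of $R$ and some base points outside the fiber of $v_i$. Let $\psi$ be $\cF_U$-measurable with $|\psi|\le1$, and let $Y$ be bounded and $\cF_{U\cup\{p_i\}}$-measurable. Since $w_i$ fixes $U$ pointwise and moves $p_i$, Theorem~\ref{thm:JT} gives
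\[
(\E[\psi Y])^2\le\E\big[\E[Y\mid\cF_U]^2\big]=\E[Y\cdot w_iY].
\]
Apply this inequality once for each $i\in I$, taking for $\psi$ the product of the current copies of $\psi_i$. For every bounded $\cH_S$-measurable $y$, we get
\begin{equation}\label{eq:box}
(\E[f_v\,y\,\varphi])^{2^{|I|}}\le\E\Big[\Phi_v\prod_\gamma w_\gamma y\Big]=\E\Big[K\prod_\gamma w_\gamma y\Big].
\end{equation}

Now suppose only that $\E[y^2\mid\cH(\partial S)]\le c$. By Lemma~\ref{lem:indep}, the conditional expectation of $(w_\gamma y)^2$ given $\cH(\cC_u\setminus\{w_\gamma S\})$ is at most $c$. Removing the factors one at a time, we see that every product of the variables $w_\gamma y$ over distinct $\gamma$ is in $L^2$. By truncation and dominated convergence, \eqref{eq:box} holds for $y$. If also $y\in\cN$, then the right side of~\eqref{eq:box} is zero, because $\prod_{\gamma\ne0}w_\gamma y$ is $\cO_u$-measurable.

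Finally, every $y\in\cN$ is the $L^2$ limit, as $c\to\infty$, of the variables $y\cdot\one[\,\E[y^2\mid\cH(\partial S)]\le c\,]$. These lie in $\cN$, and~\eqref{eq:orth} follows.

\emph{Step 3: the approximation.} Let $\cA=\cG_l(v)$ and $\cB=\cG_{l-1}(v)\vee\cO_u$. Define $\Gamma:L^2(\cB)\to L^2(\cA)$ by $\Gamma z=\E[Kz\mid\cA]$. Its adjoint is $\Gamma^*y=\E[Ky\mid\cB]$. For $y\in L^2(\cH_S)$, $z\in L^2(\cO_u)$, and a product $\varphi$, Lemma~\ref{lem:indep} gives
\[
\Gamma^*(\varphi y)=\varphi\,\E[Ky\mid\cO_u],\qquad \Gamma(\varphi z)=\varphi\,\E[Kz\mid\cH_S].
\]
The variables $\E[Kz\mid\cH_S]$ are dense in the orthogonal complement $\cN^\perp$ of $\cN$ in $L^2(\cH_S)$. Hence $\varphi y\in\ker\Gamma^*$ for $y\in\cN$, and $\varphi y\perp\ker\Gamma^*$ for $y\in\cN^\perp$. The two kinds of variables together span a dense subspace of $L^2(\cA)$. So those of the first kind span a dense subspace of $\ker\Gamma^*$. By~\eqref{eq:orth}, $f_v\perp\ker\Gamma^*$.

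Let $L=\Gamma\Gamma^*$. Then $0\le L\le1$ and $\ker L=\ker\Gamma^*$. By the spectral theorem, $r^d_v=(1-L)^df_v$ tends to $0$ in $L^2$. Moreover,
\[
f_v-r^d_v=\Gamma z^d_v,\qquad\text{where }z^d_v=\Gamma^*\sum_{i<d}(1-L)^if_v .
\]
The operators $\Gamma$ and $\Gamma^*$ are contractions in $L^\infty$, so $|z^d_v|\le2^d$.

It remains to check that $r^d$ is a family. By Lemma~\ref{lem:local}, $\Gamma$ and $\Gamma^*$ preserve $\cF_{e(v)\cup V}$-measurability. Thus $r^d_v$ is measurable with respect to both $\cF_{e(v)\cup V}$ and $\cA\subseteq\cF_{e(v)\cup R}$. By Theorem~\ref{thm:JT}, it is $\cF_{e(v)}$-measurable. It is bounded, and the construction commutes with every $\hat h$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:selection}}
\begin{proof}
If $f$ has level $0$, then $f_v$ is measurable with respect to both $\cF_{e(v)}$ and $\cF_R$. It is therefore constant, and the theorem holds. Assume the theorem for level $l-1$, and let $f$ have level $l$. We may assume that $|f_v|\le1$ and $\varepsilon<1$. We keep the notation of Lemma~\ref{lem:kernel}.

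\paragraph{The penalty.}
Let $\beta=2n+3$. Define
\[
\bar f_v=\E[f_v\mid\cG_{l-1}(v)],\qquad \Delta^d_v=\E[(r^d_v)^2\mid\cG_{l-1}(v)].
\]
For each $i\ge1$, choose $d_i$ so that $\E\Delta^{d_i}_v\le8^{-i}\varepsilon/(n\beta)$ for all $v$. This is possible because the expectation depends only on the type of $v$. Call $v$ \emph{bad} if $\Delta^{d_i}_v>4^{-i}$ for some $i$. By Markov's inequality, $v$ is bad with probability at most $\varepsilon/(n\beta)$. So the variables $f'_v=\bar f_v+\beta\cdot\one[v\text{ is bad}]$ form a family of level $l-1$ with $\mean(f')\le\mean(f)+\varepsilon$.

Let $C$ be a large set, to be chosen later. By induction, the event
\[
\cE=\{\cost_C(f')\le\mean(f)+2\varepsilon\}
\]
has positive probability. On $\cE$, no tuple from $C$ is bad, since otherwise $\cost_C(f')\ge\beta-n>n+2$. Therefore, on $\cE$, the numbers $c_\tau=\max_{v\in\tau\cap C^k}\bar f_v$ satisfy
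\begin{equation}\label{eq:c-tau}
\sum_\tau c_\tau\le\mean(f)+2\varepsilon .
\end{equation}

\paragraph{Conditioning.}
Let $\cJ$ be the union of the complexes $\cJ_{l-1}(v)$ over tuples $v$ from $C$. Let $P_\omega$ be the regular conditional probability given $\cH(\cJ)$, and let $\E_\omega$ be the corresponding expectation. For almost every $\omega$, the following hold for all tuples $v$ from $C$, with $u=v_I$.
\begin{enumerate}
\item[(i)] Under $P_\omega$, the $\sigma$-algebras $\cH_{S_u}$ for different $u$ are independent, and $f_v$ agrees with an $\cH_{S_u}$-measurable variable.
\item[(ii)] $\E_\omega f_v=\bar f_v(\omega)$ and $\E_\omega(r^d_v)^2=\Delta^d_v(\omega)$.
\item[(iii)] Under $P_\omega$, the $\sigma$-algebras $\cH_{S_u}$ and $\cO_u$ are independent, $z^d_v$ agrees with an $\cO_u$-measurable variable, and $f_v-r^d_v=\E_\omega[K_{\tau,u}z^d_v\mid\cH_{S_u}]$.
\end{enumerate}
Each item follows from Lemma~\ref{lem:indep}. For (i), adjoin the sets $S_u$ to $\cJ$ one at a time. For (ii), use $\cJ_l(v)\cap\cJ=\cJ_{l-1}(v)$. For the independence in (iii), the complexes $\cJ\cup\{S_u\}$ and $\cJ\cup(\cC_u\setminus\{S_u\})$ intersect in $\cJ$. For the identity in (iii), the complexes $\cJ_l(v)\cup\cC_u$ and $\cJ\cup\{S_u\}$ intersect in $\cJ_l(v)$.

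Fix such an $\omega\in\cE$, a type $\tau$, and $u\in\tau_I$. By (iii), the map $z\mapsto\E_\omega[K_{\tau,u}z\mid\cH_{S_u}]$ on $L^2(\cO_u,P_\omega)$ is an integral operator with kernel bounded by $1$. Its Hilbert--Schmidt norm is at most $1$, so at most $\rho^{-2}$ of its singular values exceed $\rho$. Hence the image of the ball of radius $2^{d_i}$ can be covered by a number of balls of radius $2^{-i}$ that depends only on $i$ and $d_i$. By (ii), if $v\in\tau\cap C^k$ and $v_I=u$, then $f_v$ is within distance $2^{-i}$ of this image, since $v$ is not bad. We obtain the following statement.
\begin{quote}
For every $\delta>0$ there is $N(\delta)$, independent of $C$ and $\omega$, such that for all $\tau$ and $u$, the set $\{f_v:v\in\tau\cap C^k,\ v_I=u\}$ splits into at most $N(\delta)$ clusters of diameter at most $\delta$ in $L^2(P_\omega)$.
\end{quote}

\paragraph{Choosing $C$.}
Let $B_2$ be a Ramsey witness for $B$ and $\lceil2/\varepsilon+2\rceil^n$ colors on $|I|$-tuples. Choose a finite $B_1\supseteq B_2$ such that, for each $\tau$, every $u\in\tau_I$ from $B_2$ extends to a tuple in $\tau\cap B_1^k$. Choose $\delta$ so that
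\[
|B_1|^k\,\delta^2/\varepsilon^2<\varepsilon/(2n+1).
\]
Let $C$ be a Ramsey witness for $B_1$ and $N(\delta)$ colors on $k$-tuples.

\paragraph{Selection.}
Color each $v$ from $C$ by the index of its cluster. By (R), there is $h_1\in H$ such that $h_1B_1\subseteq C$ and $\|f_v-f_{v'}\|_{L^2(P_\omega)}\le\delta$ whenever $v,v'$ from $h_1B_1$ have the same type and $v_I=v'_I$. For each $\tau$ and each $u\in\tau_I$ from $h_1B_2$, fix an extension $v(u,\tau)\in\tau$ of $u$ in $h_1B_1$. Let $\cE_u$ be the event that both of the following hold:
\begin{enumerate}
\item[(a)] $\displaystyle\sum_{\tau:\,u\in\tau_I}f_{v(u,\tau)}\le\sum_{\tau:\,u\in\tau_I}c_\tau+\varepsilon$;
\item[(b)] $|f_v-f_{v(u,\tau)}|\le\varepsilon$ for all $\tau$ and all $v\in\tau$ from $h_1B_1$ with $v_I=u$.
\end{enumerate}
The left side of (a) lies in $[-n,n]$, and by (ii) its $P_\omega$-expectation is at most $\sum_{\tau:\,u\in\tau_I}c_\tau$. By Markov's inequality, (a) has probability at least $\varepsilon/(2n+1)$. By Chebyshev's inequality and the choice of $\delta$, (b) fails with smaller probability. So $P_\omega(\cE_u)>0$. By (i), all the events $\cE_u$ occur together with positive $P_\omega$-probability.

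Take an outcome in which they all occur. Color each $u$ by the vector $(\lceil f_{v(u,\tau)}/\varepsilon\rceil)_{\tau:\,u\in\tau_I}$. By (R), there is $h_2\in H$ such that $h_2B\subseteq h_1B_2$ and the color of a tuple $u$ from $h_2B$ depends only on its type. For each type $\sigma\in\{\tau_I:\tau\in\cT\}$, pick $u_\sigma\in\sigma$ from $h_2B$. Every $v\in\tau$ from $h_2B$ satisfies
\[
f_v\le f_{v(v_I,\tau)}+\varepsilon\le f_{v(u_\sigma,\tau)}+2\varepsilon,\qquad\text{where }\sigma=\tau_I .
\]
Summing over $\tau$ and using (a) and~\eqref{eq:c-tau}, we get $\cost_{h_2B}(f)\le\mean(f)+(3n+2)\varepsilon$.

We have shown that, for almost every $\omega\in\cE$, with positive $P_\omega$-probability some $H$-translate of $B$ inside $C$ satisfies this bound. There are finitely many such translates, so one of them satisfies it with positive probability. Its cost has the same distribution as $\cost_B(f)$. Since $\varepsilon$ was arbitrary, the induction is complete.
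\end{proof}

\section{Counting types with a given order pattern}
From now on, $\mu$ is an ergodic invariant measure on $X$, and we apply the previous sections to the action of $G$ on $(X,\mu)$. The random variable $x(v)$ is $\cF_v$-measurable.

\subsection{Points and orders}
\begin{lemma}\label{lem:points}
The groups $G$ and $H$ have the same orbits on $M$.
\end{lemma}
\begin{proof}
Let $a\in M$, and let $B$ be given by (E). The variables $x(b)$ with $b\in Ga$ are independent and identically distributed. So with positive probability they all agree on $B\cap Ga$. By (L) and (E), $t(a)=1$.
\end{proof}

Call a $G$-orbit on $M$ \emph{free} if $G$ preserves no linear order on it. Since $H$ is extremely amenable, it preserves a linear order on each orbit. Fix an $H$-invariant linear order $<$ on $M$ in which the $G$-orbits are intervals and which is $G$-invariant on every orbit that is not free.

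The \emph{pattern} of a $k$-tuple is the order that $<$ induces on its coordinates. All tuples of one type have the same pattern. For $x\in X$, write $b<_xb'$ if the pairs of type $x(b,b')$ are increasing. By (L), $<_x$ is a linear order, and it orders the entries of $v$ according to the pattern of $x(v)$. It agrees with $<$ on every pair that is not inside a single free orbit.

\begin{lemma}\label{lem:eta}
There are independent uniform variables $\eta_b\in[0,1]$, indexed by the points $b$ of the free orbits, such that $g\eta_b=\eta_{gb}$ for all $g\in G$. For $b,b'$ in the same free orbit, $b<_xb'$ if and only if $\eta_b<\eta_{b'}$.
\end{lemma}
\begin{proof}
Let $P$ be a free orbit. The structure induced on $P$ is transitive and $\omega$-categorical, and it has no algebraicity. It also has weak elimination of imaginaries. Indeed, an imaginary of $P$ is an equivalence class of a tuple $c$ from $P$. Its stabilizer in $G$ contains $G_c$, and contains some $G_A$ with finite index. Then every point of $A$ has a finite $G_c$-orbit, so $A\subseteq c\subseteq P$.

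By Theorem~\ref{thm:JT-orders}, $<_x$ is a uniformly random order on $P$, that is, it has the law of the order of independent uniform variables. Let $\eta_b$ be the limiting frequency of the points $b'<_xb$ along a fixed sequence of distinct points of $P$. By the law of large numbers, this recovers the uniform variables, and almost surely it does not depend on the sequence. Hence $g\eta_b=\eta_{gb}$. In particular, $\eta_b$ is $\cF_b$-measurable, so the variables are independent across orbits as well.
\end{proof}

Fix a $k$-tuple $a$, and call a coordinate $i$ \emph{free} if $a_i$ lies in a free orbit. Let $m$ be the number of patterns of tuples in $Ga$. These patterns differ only in how they order the coordinates within each free orbit. By Lemma~\ref{lem:eta}, all such orderings occur, and the pattern of $x(a)$ is uniformly distributed on them. For a pattern $o$, let $\cT_o$ be the set of types in $\cT(a)$ with pattern $o$. Thus
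\begin{equation}\label{eq:pattern}
\mu\{x(a)\in\cT_o\}=1/m .
\end{equation}

An \emph{$o$-box} is a choice of an open interval $U_i\subseteq(0,1)$ for each free coordinate $i$. We require $U_i$ to lie to the left of $U_j$ whenever $a_i$ and $a_j$ are in the same orbit and $i$ precedes $j$ in $o$. Given an $o$-box and $v\in Ga$, let
\[
\Psi_v=\prod_{i\text{ free}}\one[\eta_{v_i}\in U_i].
\]
If $\Psi_v=1$, then $x(v)\in\cT_o$. Up to a null set, the event $\{x(a)\in\cT_o\}$ is a countable disjoint union of events of the form $\{\Psi_a=1\}$.

\subsection{The partite construction}
\begin{definition}
A \emph{labeled set} is a finite set $B\subseteq M$ with a map $\lambda$ from $B$ to the positive integers. For a $k$-tuple $\iota$ of distinct labels, an \emph{$\iota$-tuple} of $B$ is a tuple $v\in Ga\cap B^k$ with $\lambda(v_i)=\iota_i$ for all $i$. The $(1,\dots,k)$-tuples are called \emph{transversal}. A number $s$ is \emph{attainable} for $a$ if, for every labeled set, some $g\in G$ maps its transversal tuples to tuples of at most $s$ types.
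\end{definition}

By (L), to show that $s$ is attainable, it suffices to find a point $x\in X$ that takes at most $s$ values on the transversal tuples of some $G$-translate of the labeled set.

\begin{lemma}\label{lem:partite}
If $s$ is attainable for $a$, then $t(a)\le ms$.
\end{lemma}
\begin{proof}
We use labels in $[N]$, with $N$ chosen below. We first prove the following claim. For every labeled set $P$ and every $\iota$, there is a labeled set $P'$ with this property: for each $g\in G$, some $g'\in G$ maps $P$ into $P'$, preserving labels, so that $gg'$ maps the $\iota$-tuples of $P$ to tuples of at most $s$ types.

Since $s$ is attainable, we may move $P$ by an element of $G$ and assume that its $\iota$-tuples have at most $s$ types. Let $D$ be a Ramsey witness for $P$ and $t(a)$ colors. Let $P'=D\times[N]$, labeled by the second coordinate. Given $g$, color $v\in Ga\cap D^k$ by the type of $g((v_1,\iota_1),\dots,(v_k,\iota_k))$, which lies in $\cT(a)$ by (B1). Let $h\in H$ be given by (R). By (B1), the map $b\mapsto(hb,\lambda(b))$ on $P$ extends to some $g'\in G$. This proves the claim.

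Now let $B$ be the set given by (E). By Ramsey's theorem, we can choose $N$ so that every coloring of the $k$-subsets of $[N]$ with $2^{t(a)m}$ colors has a monochromatic set of size $|B|$. Let $P_0=B\times[N]$, labeled by the second coordinate. List all $k$-tuples of distinct labels as $\iota^1,\dots,\iota^Q$, and obtain $P_j$ by applying the claim to $P_{j-1}$ and $\iota^j$.

Start from the identity on $P_Q$, use the claim for $j=Q,\dots,1$, and compose the resulting maps. We get $g^*\in G$ such that, for every $\iota$, the images of the $\iota$-tuples of $P_0$ have types in a set $\Sigma_\iota\subseteq\cT(a)$ of size at most $s$.

For a $k$-subset $J\subseteq[N]$ and a pattern $o$, let $\iota(J,o)$ list $J$ according to $o$. Color $J$ by $(\Sigma_{\iota(J,o)})_o$. Take a monochromatic set of size $|B|$, and let $\pi$ be the increasing bijection from $(B,<)$ onto it. By (B1), the map $b\mapsto g^*(b,\pi(b))$ extends to an element of $G$. It sends all tuples of $Ga\cap B^k$ with pattern $o$ to tuples with types in one set of size at most $s$. By (E), $t(a)\le ms$.
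\end{proof}

\begin{corollary}\label{cor:fibers}
Let $s=t(a)/m$. Then $|\cT_o|=s$ for every pattern $o$, and $s-1$ is not attainable. Moreover, every labeled set has a $G$-translate whose transversal tuples all have types in $\cT_o$.
\end{corollary}
\begin{proof}
Fix an $o$-box and a labeled set. By Lemma~\ref{lem:eta}, with positive probability $\Psi_v=1$ for all transversal tuples $v$. Together with (L), this proves the last statement. Thus $|\cT_o|$ is attainable, and Lemma~\ref{lem:partite} gives $|\cT_o|\ge t(a)/m$. The $m$ sets $\cT_o$ partition $\cT(a)$, so equality holds. By the same lemma, $s-1$ is not attainable.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
We use the selection theorem in the following form.

\begin{lemma}\label{lem:negative}
Fix an $o$-box. Let $(f_v)_{v\in Ga}$ be bounded random variables such that $gf_v=f_{gv}$ for all $g\in G$, $f_v=0$ whenever $\Psi_v=0$, and $\E f_a<0$. For every finite $B$, there is a finite $B'\supseteq B$ such that the event
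\[
\cE=\Big\{\sum_{\tau\in\cT_o}\ \max_{v\in\tau\cap(B')^k}f_{e(v)}<0\Big\}
\]
has positive probability. On $\cE$, there is $\tau_0\in\cT_o$ with $f_{e(v)}<0$ for all $v\in\tau_0\cap(B')^k$. Further, on $\cE$ we have $\Psi_{e(v)}=1$ for all $v\in Ga\cap B^k$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:points}, we can choose a large $B'\supseteq B$ with the following property. For all $\tau\in\cT_o$ and $i\in[k]$, every $b\in B\cap Ga_i$ is the $i$th entry of some tuple in $\tau\cap(B')^k$. Theorem~\ref{thm:selection} with $\cT=\cT_o$ gives $\mu(\cE)>0$. On $\cE$, one of the maxima is negative, and we let $\tau_0$ be its type. Then $\Psi_{e(v)}=1$ for all $v\in\tau_0\cap(B')^k$. By the choice of $B'$, we get $\eta_{(b,i)}\in U_i$ for every free $i$ and every $b\in B\cap Ga_i$.
\end{proof}

\subsection{Every type is equally likely}
\begin{theorem}\label{thm:uniform}
For every $T\in\cT(a)$, we have $\mu\{x(a)=T\}=1/t(a)$.
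\end{theorem}
\begin{proof}
Let $o$ be the pattern of $T$, and let $s=t(a)/m$. Fix an $o$-box and define
\[
f_v=\big(\one[x(v)=T]-1/s\big)\,\Psi_v .
\]
We claim that $\E f_a\ge0$. Assume otherwise, and let $B$ be any labeled set. By Corollary~\ref{cor:fibers}, we may move $B$ so that its transversal tuples have types in $\cT_o$. Apply Lemma~\ref{lem:negative} and take a typical $x\in\cE$.

Let $v$ be a transversal tuple of $B$. Then $\Psi_{e(v)}=1$, so $x(e(v))\in\cT_o$. Suppose that $x(e(v))=T$. Then one of the $s$ maxima in the definition of $\cE$ equals $1-1/s$, and the others are at least $-1/s$. Their sum is nonnegative, which is impossible on $\cE$. Hence $x(e(v))\in\cT_o\setminus\{T\}$.

The tuples $e(v)$ are exactly the transversal tuples of $\{(b,\lambda(b)):b\in B\}$, which is a $G$-translate of $B$ by (B1). So $s-1$ is attainable. This contradicts Corollary~\ref{cor:fibers} and proves the claim.

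Now sum the inequality $\E f_a\ge0$ over a partition of $\{x(a)\in\cT_o\}$ into $o$-boxes. By~\eqref{eq:pattern}, we get $\mu\{x(a)=T\}\ge1/(ms)=1/t(a)$. This holds for all $t(a)$ types, so equality holds for each.
\end{proof}

Theorem~\ref{thm:uniform} determines $\mu$ on cylinder sets, so $X$ has at most one ergodic invariant measure. If $G$ is amenable, the invariant measures on $X$ form a nonempty compact convex set, whose extreme points are ergodic. By the Krein--Milman theorem, this set is a single point. Hence $G$ is uniquely ergodic.

\subsection{The measure is carried by the comeager orbit}
\begin{lemma}\label{lem:extension}
Let $T^+$ be a type of $(k+1)$-tuples, and let $T=T^+_{[k]}$. Almost surely, for every $v$ with $x(v)=T$, there is $b$ with $x(v,b)=T^+$.
\end{lemma}
\begin{proof}
For $k=0$ this follows from Lemma~\ref{lem:points}, so let $k\ge1$. Take $a^+\in T^+$ and let $a=a^+_{[k]}$. Let $o^+$ and $o$ be their patterns, and let $s=|\cT_o|$. For $v\in Ga$, let $Z_v$ be the event that $x(v)=T$ and there is no $b$ with $x(v,b)=T^+$. Assume to the contrary that $\mu(Z_a)>0$.

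Every $o^+$-box restricts to an $o$-box, and the restrictions of the rational $o^+$-boxes cover $\{x(a)\in\cT_o\}$ up to a null set. So we can fix an $o^+$-box whose restriction satisfies $\E[\one_{Z_a}\Psi_a]>0$. Put $f_v=-\one_{Z_v}\Psi_v$. By Corollary~\ref{cor:fibers} and (L), there is a labeled set $B_0$ such that every $x\in X$ takes at least $s$ values on the transversal $k$-tuples of every $G$-translate of $B_0$.

Let $B$ be any labeled set. Add to it a disjoint copy of $B_0$, for instance $\{(b,q):b\in B_0\}$ with a suitable $q$. Move $B$ so that its transversal $k$-tuples have types in $\cT_o$. Let $D$ be a Ramsey witness for $B$ and $t(a)$ colors, and apply Lemma~\ref{lem:negative} to $f$ and $D$. The event $\cE$ lies in $\cF_{M\times[k]}$, so it is independent of the variables $\eta_{(b,k+1)}$. We may therefore take a typical $x\in\cE$ such that, if coordinate $k+1$ is free, then $\eta_{(b,k+1)}\in U_{k+1}$ for all $b\in D\cap Ga^+_{k+1}$.

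By (R), there is $h\in H$ with $hB\subseteq D$ such that, for $v\in Ga$ from $hB$, the value $x(e(v))$ depends only on the type $\tau$ of $v$. Denote it by $\kappa(\tau)$. Consider the $G$-translate $\hat B=\{(hb,\lambda(b)):b\in B\}$ of $B$. On its transversal $k$-tuples, $x$ takes only values $\kappa(\tau)$ with $\tau\in\cT_o$, and it takes at least $s$ values. So every $\tau\in\cT_o$ occurs, and $\kappa$ is injective on $\cT_o$.

The event $Z_{e(v)}$ holds for every $v\in\tau_0$ from $hB$. In particular, $\kappa(\tau_0)=T$. By injectivity, every transversal $k$-tuple $p$ of $\hat B$ with $x(p)=T$ comes from $\tau_0$, and so $Z_p$ holds. Hence $x$ does not take the value $T^+$ on the transversal $(k+1)$-tuples of $\hat B$. All its values on these tuples have pattern $o^+$. Thus $|\cT_{o^+}|-1$ is attainable for $a^+$, which contradicts Corollary~\ref{cor:fibers}.
\end{proof}

There are countably many types, so almost every $x$ satisfies Lemma~\ref{lem:extension} for all $T^+$. For such an $x$, we use back-and-forth to build a bijection $g$ of $M$ with $gv\in x(v)$ for every tuple $v$. Suppose that $g$ is defined on $v$, and let $v'=gv$. To add a point $b$ to the domain, note that $x(v,b)$ restricts to $x(v)=Hv'$, so it contains a tuple $(v',b')$. To add a point $b'$ to the range, apply Lemma~\ref{lem:extension} to $T^+=H(v',b')$.

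The resulting bijection preserves all $G$-orbits of tuples, so $g\in G$. Then $x=g^{-1}x_0$. Hence $\mu(Gx_0)=1$, which completes the proof of Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{99}
\bibitem{AKL} O.~Angel, A.~S. Kechris, and R.~Lyons. Random orderings and unique ergodicity of automorphism groups. \emph{J. Eur. Math. Soc.}, 16:2059--2095, 2014.
\bibitem{Austin} T.~Austin. On exchangeable random variables and the statistics of large graphs and hypergraphs. \emph{Probab. Surv.}, 5, 2008.
\bibitem{BJM} S.~Braunfeld, C.~Jahel, and P.~Marimon. When invariance implies exchangeability (and applications to invariant Keisler measures). Preprint, 2024.
\bibitem{CT} H.~Crane and H.~Towsner. Relatively exchangeable structures. \emph{J. Symb. Log.}, 83, 2018.
\bibitem{EHKN} D.~M. Evans, J.~Hubi\v{c}ka, M.~Kone\v{c}n\'y, and J.~Ne\v{s}et\v{r}il. EPPA for two-graphs and antipodal metric spaces. \emph{Proc. Amer. Math. Soc.}, 148, 2020.
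\bibitem{GW} E.~Glasner and B.~Weiss. Minimal actions of the group $S(\mathbb{Z})$ of permutations of the integers. \emph{Geom. Funct. Anal.}, 12, 2002.
\bibitem{GO} A.~Gnedin and G.~Olshanski. Coherent permutations with descent statistic and the boundary problem for the graph of zigzag diagrams. \emph{Int. Math. Res. Not.}, 2006.
\bibitem{Gowers} W.~T. Gowers. Hypergraph regularity and the multidimensional Szemer\'edi theorem. \emph{Ann. of Math.}, 166, 2007.
\bibitem{Jahel} C.~Jahel. Unique ergodicity of the automorphism group of the semigeneric directed graph. Preprint, 2019.
\bibitem{JT} C.~Jahel and T.~Tsankov. Invariant measures on products and on the space of linear orders. \emph{J. \'Ec. polytech. Math.}, 9, 2022. arXiv:2007.00281.
\bibitem{JZ} C.~Jahel and A.~Zucker. Topological dynamics of Polish group extensions. Preprint, 2019.
\bibitem{Kallenberg} O.~Kallenberg. \emph{Probabilistic Symmetries and Invariance Principles}. Springer, 2005.
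\bibitem{KPT} A.~S. Kechris, V.~G. Pestov, and S.~Todorcevic. Fra\"iss\'e limits, Ramsey theory, and topological dynamics of automorphism groups. \emph{Geom. Funct. Anal.}, 15, 2005.
\bibitem{LS} L.~Lov\'asz and B.~Szegedy. The automorphism group of a graphon. \emph{J. Algebra}, 421, 2015.
\bibitem{Mak} Y.~Makarychev. Approximation algorithms for satisfiable and nearly satisfiable ordering CSPs. arXiv:2603.30020, 2026.
\bibitem{MNT} J.~Melleray, L.~Nguyen Van Th\'e, and T.~Tsankov. Polish groups with metrizable universal minimal flows. \emph{Int. Math. Res. Not.}, 2016.
\bibitem{NR} J.~Ne\v{s}et\v{r}il and V.~R\"odl. The partite construction and Ramsey set systems. \emph{Discrete Math.}, 75, 1989.
\bibitem{NVT} L.~Nguyen Van Th\'e. More on the Kechris--Pestov--Todorcevic correspondence: precompact expansions. \emph{Fund. Math.}, 222, 2013.
\bibitem{PS} M.~Pawliuk and M.~Soki\'c. Amenability and unique ergodicity of automorphism groups of countable homogeneous directed graphs. \emph{Ergodic Theory Dynam. Systems}, 40, 2020.
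\bibitem{Pestov} V.~G. Pestov. On free actions, minimal flows, and a problem by Ellis. \emph{Trans. Amer. Math. Soc.}, 350, 1998.
\bibitem{Z14} A.~Zucker. Amenability and unique ergodicity of automorphism groups of Fra\"iss\'e structures. \emph{Fund. Math.}, 226, 2014.
\bibitem{Z16} A.~Zucker. Topological dynamics of automorphism groups, ultrafilter combinatorics, and the generic point problem. \emph{Trans. Amer. Math. Soc.}, 368, 2016.
\end{thebibliography}

\end{document}
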